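\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\al}{\alpha}
\newcommand{\de}{\Delta}
\newcommand{\la}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vfi}{\varphi}
\newcommand{\vp}{\varpi}
\newcommand{\tN}{\tilde N}
\newcommand{\tM}{\tilde M}
\newcommand{\tom}{\tilde\omega}
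\newcommand{\thh}{\tilde h}
\newcommand{\hC}{\hat C}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ph}{ph}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{defone}{Definition 1}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}

\begin{center}
{\LARGE\bf Locally compact quantum group and groupoid analogues}

\medskip

{\LARGE\bf of the real semisimple Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent{\sc Abstract}

\medskip

\noindent E.~Koelink and J.~Kustermans deformed the normalizer of $SU(1,1)$ in $SL(2,\C)$ into a locally compact quantum group. We extend their theorem to every real semisimple Lie algebra. For each real form $G_0$ of a simply connected or adjoint complex semisimple group, and each $0<q<1$, we construct a unimodular measured quantum groupoid that deforms $G_0$. Its base is the finite set of open $G_0$-orbits on the flag variety. In particular we obtain locally compact quantum groups deforming $SL(2n+1,\R)$, $PGL(2n,\R)$, $SL(n,\mathbb H)$, $Spin(2n+1,1)$, $E_{6(-26)}$ and the normalizer of $Spin(2n,1)$ in $Spin(2n+1,\C)$. The quantized matrix coefficients are realized as affiliated operators, and the Haar weight is a trace weighted by one of them. No special functions are needed.

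\section*{Introduction}

The attempt to $q$-deform non-compact semisimple Lie groups by operator algebras began with a negative result. Woronowicz \cite{Wo} found that the natural representations of the quantized function algebra of $SU(1,1)$ have no tensor product. Korogodsky \cite{Ko} saw that matters improve for the normalizer of $SU(1,1)$ in $SL(2,\C)$. Koelink and Kustermans \cite{KK} then proved that, for every $0<q<1$, this normalizer deforms into a unimodular locally compact quantum group in the sense of \cite{KV}. Their argument is built on $q$-hypergeometric functions of one variable.

Complex semisimple groups can be deformed by the Drinfeld double construction \cite{PW}. For $|q|=1$, the totally positive part of $SL(N,\R)$ was recently turned into a locally compact quantum group \cite{DSSV}, and the other split classical types are treated in \cite{DJM}. For real $q$, the convolution algebra of any real form is quantized in \cite{DC5}, but by a coideal rather than a quantum group. As far as we know, for real $q$ the Lie algebra $\mathfrak{su}(1,1)$ has remained the only simple one, neither compact nor complex, whose Drinfeld--Jimbo deformation has been integrated to a locally compact quantum group.

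The work closest to ours is a programme of De Commer. He showed that an action of a quantum group on a type I factor produces a second quantum group \cite{DC1}, and that the action of $SU_q(2)$ on the quantum projective plane produces the example of Koelink and Kustermans \cite{DC2}. In \cite{DC3} he proposed to reach other real forms from quantum symmetric spaces, and pointed out that a finite sum of type I factors leads to a quantum groupoid. He determined the von Neumann algebras of these spaces in \cite{DC4}, following the work on $K$-matrices in \cite{BK,DM}. Two problems remained. If the real form has no compact Cartan subgroup, the algebra has a diffuse centre, and the method does not apply as it stands. Also, in higher rank the output had not been identified as a deformation of the real form. We solve both problems.

The objects we aim for are the following special measured quantum groupoids, see \cite{Le,En,Cr}.

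\begin{defone}
Let $X$ be a finite set. A unimodular measured quantum groupoid with base $X$ consists of a von Neumann algebra $M$, two commuting partitions of unity $(\ell_x)_{x\in X}$, $(r_x)_{x\in X}$ by non-zero projections of $M$, and a coassociative normal injective $^*$-homomorphism $\de:M\to M\ot M$ with
$$\de(1)=\sum_y r_y\ot\ell_y,\qquad \de(\ell_x)=\de(1)(\ell_x\ot1),\qquad \de(r_x)=\de(1)(1\ot r_x).$$
We require a normal semifinite faithful weight $\vfi$, with all $\ell_x,r_x$ in its centralizer, such that
$$(\io\ot\vfi)\de(m)=\sum_x\vfi(\ell_xm\ell_x)\,\ell_x,\qquad(\vfi\ot\io)\de(m)=\sum_x\vfi(r_xmr_x)\,r_x$$
whenever $m\in M^+$ and $\vfi(m)<\infty$.
\end{defone}

If $X$ is a point, this is exactly a unimodular locally compact quantum group. Our results are as follows.

\begin{thmA}
Let $G$ be a simply connected or adjoint complex semisimple group, $G_0$ the group of fixed points of any antiholomorphic involution of $G$, and $X$ the set of open $G_0$-orbits on the flag variety of $G$. For every $0<q<1$ there is a unimodular measured quantum groupoid $(M,\de)$ with base $X$ that deforms $G_0$.
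\end{thmA}

\begin{thmB}
For every $0<q<1$ and $n\geq1$, each of the groups
$$SL(2n+1,\R),\quad PGL(2n,\R),\quad SL(n,\mathbb H),\quad Spin(2n+1,1),\quad E_{6(-26)},$$
as well as the normalizer of $Spin(2n,1)$ in $Spin(2n+1,\C)$, deforms into a unimodular locally compact quantum group.
\end{thmB}

The word ``deforms'' is made precise in Theorem \ref{thm.gen}. The quantized function algebra acts faithfully by operators affiliated with $M$, and $\de$ extends its algebraic comultiplication. In the quantum group case, no smaller invariant subalgebra of $M$ carries these operators. The last family in Theorem B begins with the example of \cite{KK} and continues with the de Sitter group. Theorem A also explains the normalizer in \cite{KK}: $SU(1,1)$ has two open orbits on the Riemann sphere, and its normalizer has one.

Two limitations should be stated. If $G_0$ has no compact Cartan subgroup, the Hopf $^*$-algebra that we integrate is an explicit bicharacter twist of the standard real form, and we do not treat the untwisted one. For the real forms where we only get a groupoid, such as $SU(2,1)$, we do not prove that a quantum group is impossible.

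Here is the idea. The quantum symmetric space $N$ is generated by a matrix with a Cholesky decomposition, whose triangular factor we call $C$. The compact form of $G$, with its matrix of coefficients $u$, acts on $N$ by a map $\al$. We show that
$$Y=C\,u\,\al(C)^{-1},$$
suitably normalized, satisfies the relations of quantum $G_0$ and commutes with $\al(N)$. This is a quantum form of the dressing action. The algebra $M$ is essentially the commutant of $\al(N)$, so its coassociativity is inherited from the compact form. We remove the diffuse centre of $N$ by taking a crossed product with a torus, and later divide this torus out again.

Section 1 describes the algebraic objects. In Section 2 we quote the two results on quantum symmetric spaces that we need, and define $M$. Sections 3 and 4 construct the comultiplication and the Haar weight; they are a direct version, for a finite base, of the reflection technique of \cite{DC1}. The theorem on the matrix coefficients is stated at the end of Section 4 and proved in Section 5. The appendix contains the Cholesky decomposition and a decay estimate.

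\section*{Notations and conventions}

We fix $0<q<1$ and a simply connected or adjoint complex semisimple group $G$ with Lie algebra $\fg$. Let $U$ be a maximal compact subgroup, $g\mapsto g^*$ the antiholomorphic anti-involution that inverts $U$, and $T$ a maximal torus of $U$. We write $P$ for the character lattice of $T$, $P^+$ for the dominant weights, $Q$ for the root lattice, $W$ for the Weyl group, $w_0$ for its longest element and $\rho$ for the half sum of the positive roots. The inner product on $P\ot\R$ is invariant under all automorphisms of the root system.

For $U_q(\fg)$, its $R$-matrix $\cR$ and the Hopf $^*$-algebra $\cO_q(U)$ we follow \cite[Sec.~1]{DM}. Without its $^*$-structure, $\cO_q(U)$ is denoted by $\cO_q(G)$. A \emph{module} is a finite dimensional $^*$-representation of $U_q(\fg)$ with weights in $P$. The irreducible module $V_\vp$ has unit highest and lowest weight vectors $\xi_\vp$ and $\xi_\vp^-$.

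A \emph{matrix} over an algebra $\cB$ is a family $Y^V\in\End(V)\odot\cB$, indexed by the modules, that commutes with module maps. Equivalently, it is a linear map $f\mapsto Y(f)$ from $\cO_q(G)$ to $\cB$. Its entries are written $Y(\xi,\eta)$. We write $Y^\ot$ for the family $Y^{V\ot V'}$, and $Y_1,Y_2$ for $Y$ placed in the first or second leg. A family $(c_\mu)_{\mu\in P}$ is viewed as the diagonal matrix that acts as $c_\mu$ on vectors of weight $\mu$. Examples are the elements of $T$ and $q^\chi=(q^{(\chi,\mu)})_\mu$.

The identity map of $\cO_q(U)$ is a unitary matrix $u$, and
$$u^\ot=u_1u_2,\qquad \cR\,u_1u_2=u_2u_1\cR,\qquad \cR^*=\cR_{21}.$$
Here $\cR$ is $q^{-(\wt_1,\wt_2)}$ plus terms that raise weights in the first leg and lower them in the second. The antipode $\kappa$ and the modular group of the Haar state $h$ satisfy $\kappa^2(u)=q^{-2\rho}uq^{2\rho}$ and $\sigma^h_t(u)=q^{-2it\rho}uq^{-2it\rho}$. The torus acts on the von Neumann algebra $(L^\infty_q(U),\de_U)$ by $\sL_t(u)=t^{-1}u$ and $\sR_t(u)=ut$. An element $a$ has weight $\mu=\wt a$ if $\sR_t(a)=\mu(t)a$. The elements $b_\vp=u(\xi_\vp^-,\xi_\vp)$ are normal and injective in $L^\infty_q(U)$, see \cite{RY}, and
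\begin{equation}\label{eq.b}
b_\vp\,u(\xi,\eta)=q^{(w_0\vp,\wt\xi)-(\vp,\wt\eta)}\,u(\xi,\eta)\,b_\vp .\tag{1}
\end{equation}
In particular $\sigma^h_t=\Ad|b_{2\rho}|^{it}$.

Algebraic and completed tensor products are written $\odot$ and $\ot$, and $\io$ is an identity map. We write $\ph$ for the phase in a polar decomposition, and $\psi_k$ for the perturbation of a weight $\psi$ by a positive operator $k$ affiliated with its centralizer.

\section{The $^*$-algebras underlying quantum $G_0$}

Let $\tau$ be an involution of the Dynkin diagram, possibly trivial. It acts on $P$, $T$, $G$ and $U_q(\fg)$. For a matrix $Y$ we put $\tau(Y)^V=Y^{V^\tau}$, where $V^\tau$ is $V$ with the action composed with $\tau$. Also $\cR_\tau=(\io\ot\tau)\cR$.

Since $G$ is simply connected or adjoint, $\tau$ permutes a basis $(\mu_i)_{i\in I}$ of $P$. Let $I_1$ contain one index from each two-element orbit. Define $p:P\to P$ by $p\mu_i=\mu_i-\tau\mu_i$ for $i\in I_1$ and $p\mu_i=0$ otherwise, and put
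$$S=\{\,t\in T\mid \mu_i(t)=1\text{ for all } i\notin I_1\,\},\qquad \Omega=q^{(\wt_1,\,p\wt_2)}.$$
The fixed group $T^\tau$ is connected and $T=T^\tau\times S$. The weights $\mu$ and $p\mu$ agree on $S$. Moreover $p(1-\tau)=1-\tau$ and $\tau p=-p$.

Fix a central element $c$ of $U$. For $x,y\in T$ with $x\tau(x)=y\tau(y)=c$, put
$$G_{xy}=\{\,g\in G\mid \tau(g)^*xg=y\,\},\qquad E_x=\bigl(q^{-(\mu,\mu-\tau\mu)/2}\mu(x)\bigr)_{\mu\in P}.$$
The group $G_{xx}$ is the real form with Cartan involution $\tau\circ\Ad x$, and $G_{xy}G_{yz}\subseteq G_{xz}$.

\begin{definition}\label{def.alg}
The $^*$-algebra $\cO_q(G_{xy})$ is generated by the entries of a matrix $Y$, equal to $1$ on the trivial module, with the relations
\begin{equation}\label{eq.rel}
Y^\ot=\Omega\,Y_1Y_2\,\Omega^{-1},\qquad \tau(Y)^*E_xY=E_y .
\end{equation}
\end{definition}

The first relation describes $\cO_q(G)$ with its product twisted by a bicharacter of the grading by left and right weights. The second relation defines a $^*$-structure on this algebra. It is anti-multiplicative because
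$$(\tau\ot\tau)(\Omega)\,\Omega=q^{(\wt_1,(1-\tau)\wt_2)}=(E_x)_1(E_x)_2(E_x^\ot)^{-1},$$
and involutive because $\tau(E_x)^*=c^{-1}E_x$. The coproduct of $\cO_q(G)$ gives $^*$-homomorphisms $\cO_q(G_{xz})\to\cO_q(G_{xy})\odot\cO_q(G_{yz})$. Thus $\cO_q(G_{xx})$ is a Hopf $^*$-algebra, which at $q=1$ is the coordinate ring of $G_{xx}$.

If $\tau=\io$, then $S$ and $\Omega$ are trivial and we have the standard real forms. For $G=SL(2,\C)$ and $x=\mathrm{diag}(i,-i)$, the algebra $\cO_q(G_{xx})\oplus\cO_q(G_{x,-x})$ is the one used in \cite{KK}.

\section{The von Neumann algebra underlying quantum $G_0$}

We start from a quantum symmetric space. Let $\tau$ be the diagram involution in the inner class of the Cartan involution of $G_0$. In the next two theorems $G$ is simply connected.

\begin{theorem}[\cite{BK,DM}]\label{thm.K}
There are a central element $c\in U$ and an invertible scalar matrix $K$ with
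\begin{equation}\label{eq.K}
K^\ot=\cR^{-1}K_1\cR_\tau K_2,\qquad K^*=c^{-1}\tau(K),
\end{equation}
and with the following properties.
\begin{enumerate}
\item $K$ depends continuously on $q$. As $q\to1$ it tends to an element $k\in G$ such that $\theta=\tau\circ\Ad k$ is a Cartan involution for $G_0$, with $T$ in maximally split position.
\item $K$ maps vectors of weight $\mu$ to sums of vectors with weights in $\tau(\theta\mu+(1-\theta)Q)$.
\end{enumerate}
\end{theorem}

This is the $^*$-character of \cite[Sec.~4]{DM}. The sign factor in their version of (\ref{eq.K}) disappears if one multiplies $K^{V_\vp}$ by $\vp(x_0)$, where $x_0\in T$ takes the Vogan signs as its values on the simple roots. The matrix is a product of diagonal matrices, Lusztig's braid operators, and the quasi $K$-matrix of \cite{BK} for the parameter $s=0$. The quasi $K$-matrix has weights in $(1-\theta)Q$ by its defining recursion. It is integral by \cite{BW} and equals $1$ at $q=1$. Properties (1) and (2) are read off from this description.

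Put $Z=\tau(u)^*Ku$. By the relations for $u$, this matrix also satisfies (\ref{eq.K}). Let $\cA\subseteq\cO_q(U)$ be the $^*$-algebra generated by its entries, and $N\subseteq L^\infty_q(U)$ its weak closure. Then $\de_U$ restricts to an ergodic action $\al$ on $N$, with invariant state $\om=h|_N$ and $\al(Z)=\tau(u)^*Zu$. The corner entries $Z_\vp=Z(\xi_\vp,\xi_\vp)$ have weight $\vp-\tau\vp$. We check in the appendix that
\begin{equation}\label{eq.Z}
Z_\vp a=q^{-(\vp+\tau\vp,\wt a)}aZ_\vp\ \ (a\in\cA),\qquad Z_{\vp+\chi}=q^{(\vp,\chi-\tau\chi)}Z_\vp Z_\chi,\qquad Z_\vp^*=\vp(c)^{-1}Z_{\tau\vp}.
\end{equation}
So $Z_\vp$ is normal and its phase is central in $N$. If $\tau\vp=\vp$, we also write $\tau$ for the operator on $V_\vp$ that implements $\tau$ and fixes $\xi_\vp$.

\begin{theorem}[{\cite[Secs.~4--6]{DC4}}]\label{thm.N}
The $Z_\vp$ are injective, and there is a finite set $X$ such that:
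\begin{enumerate}
\item $N=\bigoplus_{x\in X}L^\infty(T/T^\tau)\ot B(H_x)$, and $T$ acts on the centre of each summand by translation. Up to a constant, $\om$ is the integral over $T/T^\tau$ of $\sum_x\Tr(|Z_\rho|\,\cdot\,)$.
\item On the summand $x$, the phases of the $Z_\vp$ with $\tau\vp=\vp$ are scalars. They define a point of $T/(1-\tau)T$, and this identifies $X$ with one orbit of $W^\tau$.
\item (Harish-Chandra formula.) For $x\in X$, represented by an element of $T$, there is a positive element $a$ of the complexified torus such that $\Tr(q^{2\rho}\tau K^{V_\vp})=\Tr(\tau xa|V_\vp)$ whenever $\tau\vp=\vp$.
\end{enumerate}
\end{theorem}

Let $\Gamma$ be the group of central elements of $U$ that lie in $(1-\theta)T$. If $\zeta=t\theta(t)^{-1}\in\Gamma$, Theorem \ref{thm.K}(2) gives $\tau(t)^{-1}Kt=\zeta K$. So, by means of the maps $\sL_t$, the group $\Gamma$ acts on $N$ through $Z\mapsto\zeta Z$. This action commutes with $\al$, preserves $\om$ and translates $X$.

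If $G$ is adjoint, we carry out all this for its simply connected cover, and then replace $\cA$, $N$, $X$ by $\cA^\Gamma$, $N^\Gamma$, $X/\Gamma$. Since $\tau$ has connected fixed group in the adjoint torus, the stabilizer in $\Gamma$ of a summand consists of the elements $\tau(z)^{-1}z$ with $z$ central. Such an element acts as $\sR_z$. Hence the new $\cA$ lies in $\cO_q(U)$ for the adjoint group, it contains the entries of $Z$ for all modules of that group, and Theorem \ref{thm.N}(1) remains true. From now on $G$ is of either type.

Let $1_x$ be the unit of the summand $x$. By (\ref{eq.Z}) we can write
$$Z_\vp=q^{(\vp,\vp-\tau\vp)/2}\,\epsilon_\vp\,\la_{\vp+\tau\vp},$$
with $\epsilon_\vp$ unitary and $\la_{\vp+\tau\vp}$ positive, both multiplicative in $\vp$. Extend $\epsilon$ to $P$. Define central unitaries $v_\mu$, multiplicative in $\mu\in P$, by $v_{\mu_i}=\epsilon_{\mu_i}$ for $i\in I_1$ and $v_{\mu_i}=1$ otherwise. Then $v_\mu$ has weight $p\mu$. The diagonal matrix $\epsilon\,\tau(v)v^{-1}$ has central entries of weight $0$. On the summand $x$ it is therefore an element of $T$, which we also call $x$. It satisfies $x\tau(x)=c$.

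\begin{lemma}\label{lem.form}
Each $G_{xx}$ is isomorphic to $G_0$, and $X$ is in bijection with the set of open $G_0$-orbits on the flag variety.
\end{lemma}
\begin{proof}
Let $G$ be simply connected. The twisted characters $\Tr(\tau g|V_\vp)$ give coordinates on the space of semisimple conjugacy classes in the coset $\tau G$. This space is the quotient of $T_\C/(1-\tau)T_\C$ by $W^\tau$, see \cite{Mo}. By Theorems \ref{thm.K}(1) and \ref{thm.N}(3), the class of $\tau xa$ depends continuously on $q$ and tends to the class of $\tau k$. The same then holds for its compact part, the class of $\tau x$. This class lies in a finite set, since $(\tau x)^2=c$. So $\tau x$ is conjugate to $\tau k$, and $G_{xx}\cong G_0$.

Under $g\mapsto\tau(g)^*xg$, the open Borel orbits on $G_{xx}\backslash G$ correspond to the points of the $W^\tau$-orbit of $x$ in $T/(1-\tau)T$, see \cite{RS}. Finally, $g\mapsto\tau(g)^*xgx^{-1}$ identifies the normalizer of $G_{xx}$, modulo $G_{xx}$, with $\Gamma$. The image of this normalizer in the adjoint group is the adjoint real form, which settles the adjoint case.
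\end{proof}

We now remove the diffuse centre. Form the crossed products
$$\tN=N\rtimes_{\sR}S,\qquad \cQ=L^\infty_q(U)\rtimes_{\sL\sR}S,$$
with implementing unitaries $g_s$ in both cases and with dual weights $\tom$ and $\thh$. We extend $\sL_t$ and $\sR_t$ so that they fix the $g_s$. Put $\cL=L^2(\cQ)$.

Every $\mu\in P\ot\R$ is the sum of a $\tau$-fixed vector and a vector $\mu'$ with $q^{-it\mu'}\in S$ for all real $t$. Put $\la_{\mu'}^{it}=g_{q^{-it\mu'}}$. Together with the $\la_{\vp+\tau\vp}$, this defines strongly commuting positive operators $\la_\mu$ affiliated with $\tN$, multiplicative in $\mu$, such that
\begin{equation}\label{eq.La}
\la_\mu a\la_\mu^{-1}=q^{-(\mu,\wt a)}a\qquad\text{for weight vectors }a\in N .
\end{equation}

\begin{lemma}\label{lem.cross}
\begin{enumerate}
\item The rule $g_s\mapsto g_s\ot g_s$ extends $\de_U$ to a comultiplication $\de_\cQ$ on $\cQ$, and $\al$ to a right action $\al:\tN\to\tN\ot\cQ$. The weight $\thh$ is left and right invariant, and $\tom$ is invariant.
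\item $\tN=\bigoplus_xB(L^2(S)\ot H_x)$, and $\tom=\Tr_d$ with $d$ a constant multiple of $\la_{2\rho}$.
\item All $H_x$ have the same dimension.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $(\sR_s\ot\sL_s)\de_U=\de_U$. So $\de_U$ and $\al$ intertwine the given actions of $S$ with the diagonal ones, and they extend to the crossed products. Let $\hat\chi$, for $\chi\in\hat S$, be the dual action. Then $\al\hat\chi=(\hat\chi\ot\io)\al$ and $\de_\cQ\hat\chi=(\hat\chi\ot\io)\de_\cQ=(\io\ot\hat\chi)\de_\cQ$. Since $\tom=\om\circ\sum_\chi\hat\chi$ and $\thh=h\circ\sum_\chi\hat\chi$, the invariance follows from that of $h$.

(2) The $v_\mu$ generate the centre $L^\infty(S)$ of $1_xN$. So $1_xN=L^\infty(S)\ot B(H_x)$, where we identify $B(H_x)$ with the $S$-fixed part. This part contains the $1_x|Z_\vp|$. Now use Theorem \ref{thm.N}(1).

(3) If some $H_x$ is finite dimensional, Lemma \ref{lem.decay} of the appendix applies to $f=1_x$. It shows that $1_x$ is invariant, so $X$ is a point. Otherwise all $H_x$ are separable and infinite dimensional.
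\end{proof}

The operator $|Z_\rho|$ is injective and of trace class on $H_x$. So each $L^2(S)\ot H_x$ has a product basis of joint eigenvectors of the $\la_\mu$, and the joint eigenspaces are finite dimensional. Let $F\subseteq\tN$ be the $^*$-algebra of elements with finitely many non-zero coefficients in these bases. Let $F_N\subseteq N$ be spanned by the products $v_\mu f$, where $f\in B(H_x)$ has finitely many non-zero coefficients. Then $F$ is spanned by the products of elements of $F_N$ with minimal spectral projections of $s\mapsto g_s$.

By matching the bases of the $H_x$, we identify all $L^2(S)\ot H_x$ with one space $\cH$. Put $\cH_X=\ell^2(X)\ot\cH$, let $e_{xy}$ be the matrix units of $B(\ell^2(X))$, and write
$$\tN=\ell^\infty(X)\ot B(\cH),\qquad N_0=1\ot B(\cH),\qquad \fA_1=B(\cH_X)\ot\cQ .$$
Note that $g_s\in N_0$. The automorphisms $\gamma_s=\Ad g_s\ot\sL_s$ of $\fA_1$, for $s\in S$, fix $\al(\tN)$ pointwise.

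\begin{definition}
We put $\tM=\fA_1\cap\al(N_0)'$, and let $M$ be the fixed point algebra of $\gamma$ in $\tM$. It contains the commuting projections $\ell_x=1_x\ot1$ and $r_x=\al(1_x)$.
\end{definition}

Every $\ell_xr_y$ is non-zero, because $(\io\ot h)\al(1_y)=\om(1_y)1$. Since $N_0$ is a type I factor, multiplication identifies $\tM\ot N_0$ with $\fA_1$. Accordingly $\cH_X\ot\cL=\cK\ot\cH$, and $\tM$ acts faithfully on $\cK$. If $\tau=\io$, then $M=\tM$ is stably isomorphic to $L^\infty_q(U)$.

\section{The comultiplication of quantum $G_0$}

The comultiplication will be $\io\ot\de_\cQ$, read through a suitable isomorphism. For $k\geq1$ put $\fA_k=B(\cH_X)\ot\cQ^{\ot k}$. Let $\al_k:\tN\to\fA_k$ be the iterated action, and put $\tM_k=\fA_k\cap\al_k(N_0)'$. This algebra contains $\ell_x=1_x\ot1$ and $r_x=\al_k(1_x)$. Write $\Pi=\sum_yr_y\ot\ell_y$.

Let $m\in r_y\tM_kr_{y'}$ and $m'\in\ell_y\fA_l\ell_{y'}$. Then $e_{y'y}m'\in\tN\ot\cQ^{\ot l}$, so we can define
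\begin{equation}\label{eq.box}
m\boxtimes m'=(m\ot1)\,(\al_k\ot\io)(e_{y'y}m')\in\fA_{k+l}.
\end{equation}

\begin{lemma}\label{lem.box}
The map $m\ot m'\mapsto m\boxtimes m'$ extends to an isomorphism $\Pi(\tM_k\ot\fA_l)\Pi\to\fA_{k+l}$. It sends $\Pi(1\ot b)$ to $(\al_k\ot\io)(b)$ for $b\in\tN\ot\cQ^{\ot l}$, and it maps $\Pi(\tM_k\ot\tM_l)\Pi$ onto $\tM_{k+l}$.
\end{lemma}
\begin{proof}
The rule $m\ot e_{yy'}\mapsto m$ is an isomorphism $\Pi(\tM_k\ot B(\ell^2(X)))\Pi\to\tM_k$. Tensor it with $N_0\ot\cQ^{\ot l}$, and use $\tM_k\ot N_0=\fA_k$. The result is (\ref{eq.box}), and it acts on $\Pi(1\ot b)$ as claimed. So $\Pi(1\ot\al_l(N_0))$ corresponds to $\al_{k+l}(N_0)$. Taking relative commutants gives the last statement.
\end{proof}

The map $\io\ot\de_\cQ$ sends $\tM$ into $\tM_2$. We let $\de(m)\in\Pi(\tM\ot\tM)\Pi$ be the element that corresponds to $(\io\ot\de_\cQ)(m)$.

\begin{theorem}\label{thm.coass}
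The map $\de$ is coassociative, it acts on $1$, $\ell_x$, $r_x$ as in Definition 1, and $\de(M)\subseteq M\ot M$.
\end{theorem}
\begin{proof}
The values on $1$, $\ell_x$ and $r_x$ follow from Lemma \ref{lem.box}. Since $\al$ is a multiplicative map and an action, (\ref{eq.box}) gives $(m\boxtimes m')\boxtimes m''=m\boxtimes(m'\boxtimes m'')$ and
$$(\io\ot\de_\cQ\ot\io)(m\boxtimes m')=(\io\ot\de_\cQ)(m)\boxtimes m',\qquad(\io\ot\io\ot\de_\cQ)(m\boxtimes m')=m\boxtimes(\io\ot\de_\cQ)(m')$$
for elements of $\tM$. So $(\de\ot\io)\de(m)$ and $(\io\ot\de)\de(m)$ correspond, under one and the same isomorphism, to the image of $m$ under the iterated comultiplication of $\cQ$. Hence they are equal.

Consider the automorphisms $\gamma_s\ot\io$ and $\Ad\al(g_s)\ot\sL_s$ of $\fA_2$. They send $m\boxtimes m'$ to $\gamma_s(m)\boxtimes m'$ and $m\boxtimes\gamma_s(m')$, respectively. The second one equals $\Ad g_s\ot\sL_s\sR_s\ot\sL_s$. Because $(\sR_s\ot\sL_s)\de_\cQ=\de_\cQ$, both send $(\io\ot\de_\cQ)(m)$ to $(\io\ot\de_\cQ)(\gamma_s(m))$. Thus $(\gamma_s\ot\io)\de=\de\gamma_s=(\io\ot\gamma_s)\de$, which proves the inclusion.
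\end{proof}

\section{The Haar weight on $(M,\de)$}

We construct the weight on $\tM$, prove its right invariance directly, and obtain left invariance from an anti-automorphism.

Identify $L^2(\tN)$ with $\cH_X\ot\overline\cH$, and write $[n]$ for the GNS-vector of $n$ with respect to $\tom$. Let $J$ and $\nabla=d\,(JdJ)^{-1}$ be the modular data. The algebra $\mathfrak B=B(L^2(\tN))\ot\cQ$ is the tensor product of $\tM$, $\al(N_0)$ and $JN_0J\ot1$. Let $R_\cQ$ be the unitary antipode of $\cQ$; it preserves $\thh$ by unimodularity. Let $j$ be the anti-automorphism $a\ot b\mapsto Ja^*J\ot R_\cQ(b)$ of $\mathfrak B$.

By \cite[Prop.~2.4]{Va}, there is a unitary $\cU\in\mathfrak B$ with $(\io\ot\psi)(\cU)[n]=[(\io\ot\psi)\al(n)]$ for $\psi\in\cQ_*$, and
$$\al(n)=\cU(n\ot1)\cU^*,\qquad(\io\ot\de_\cQ)(\cU)=\cU_{12}\cU_{13},\qquad j(\cU)=\cU .$$
For $t'=q^{-2it\rho}\in T$ we have $\sigma_t^{\tom}=\sR_{t'}$ and $\sigma_t^{\thh}=\sL_{t'}^{-1}\sR_{t'}$. Moreover $(\io\ot\sR_{t'})\al=\al\sR_{t'}$ and $(\io\ot\sL_{t'}^{-1})\al=(\sR_{t'}\ot\io)\al$. Therefore
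\begin{equation}\label{eq.mod}
(\io\ot\sigma_t^{\thh})(\cU)=(\nabla^{it}\ot1)\,\cU\,(\nabla^{it}\ot1).
\end{equation}

Put $\Phi=\Tr_{\nabla^{-1}}\ot\thh$ on $\mathfrak B$. By (\ref{eq.mod}) we have $\sigma^\Phi_t(\cU)=\cU(\nabla^{2it}\ot1)$, and so $\sigma_t^\Phi(\al(n))=\al(\sigma_t^{\tom}(n))$. Hence $\sigma^\Phi$ is implemented on both $\al(\tN)$ and $J\tN J\ot1$ by the positive operator $k=\al(d)(JdJ\ot1)$. These two algebras thus lie in the centralizer of $\Phi_{k^{-1}}$. It follows that
$$\Phi_{k^{-1}}=\vfi\ot\Tr\ot\Tr$$
for a unique normal semifinite faithful weight $\vfi$ on $\tM$, and that $\ell_x,r_x$ lie in the centralizer of $\vfi$. Equivalently, the weight $\Phi_1=\Tr_{d^{-1}}\ot\thh$ on $\fA_1=\tM\ot N_0$ is given by
\begin{equation}\label{eq.phi}
\Phi_1(b)=(\vfi\ot\Tr)_{\al(d)}(b)=\sum_y(\vfi\ot\tom_y)(r_ybr_y),
\end{equation}
where $\tom_y$ is the restriction of $\tom$ to $1_y\tN\cong N_0$.

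\begin{proposition}\label{prop.right}
If $m\in\tM^+$ and $\vfi(m)<\infty$, then $(\vfi\ot\io)\de(m)=\sum_y\vfi(r_ymr_y)\,r_y$.
\end{proposition}
\begin{proof}
Call the two sides $m'$ and $m''$. The element $m'$ lies in the extended positive part of $\tM$. It commutes with the $\ell_y$, because $r_y$ is in the centralizer of $\vfi$ and $(r_y\ot1)\Pi=(1\ot\ell_y)\Pi$. So it is affiliated with $\tN\ot\cQ$.

Take $n\in\tN$ with $\tom(n^*n)<\infty$, and $\eta\in\cL$ with vector functional $\psi$. Put $b=\al(n)^*m\al(n)$ and $\zeta=\cU([n]\ot\eta)$. The right invariance of $\thh$ and (\ref{eq.phi}) give
$$(\Phi_1\ot\psi)\bigl((\io\ot\de_\cQ)(b)\bigr)=\Phi_1(b)\,\|\eta\|^2=\sum_y\vfi(r_ymr_y)\,\tom(1_yn^*n)\,\|\eta\|^2=\langle m''\zeta,\zeta\rangle .$$
Under Lemma \ref{lem.box}, the element $(\io\ot\de_\cQ)(b)$ corresponds to $(1\ot\al(n)^*)\de(m)(1\ot\al(n))$. By (\ref{eq.phi}), the left hand side therefore also equals
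$$(\tom\ot\psi)\bigl(\al(n)^*m'\al(n)\bigr)=\langle m'\zeta,\zeta\rangle .$$
Polarizing in $n$ and in $\eta$, we find that the quadratic forms of $m'$ and $m''$ agree on the span of the vectors $\zeta$. This span is dense, the form of $m'$ is closed, and $m''$ is bounded. So $m'=m''$.
\end{proof}

\begin{proposition}\label{prop.R}
There is an anti-automorphism $R$ of $\tM$ that exchanges $\ell_x$ and $r_x$, preserves $\vfi$, and satisfies $\de R=\mathrm{flip}\circ(R\ot R)\de$.
\end{proposition}
\begin{proof}
The anti-automorphism $R_1=\Ad\cU\circ j$ of $\mathfrak B$ exchanges $\al(n)$ and $Jn^*J\ot1$. So it restricts to an anti-automorphism $R$ of $\tM$ that exchanges $\ell_x$ and $r_x$.

The Connes cocycle of $\Phi\circ\Ad\cU$ with respect to $\Phi$ is $\cU^*\sigma_t^\Phi(\cU)=\nabla^{2it}\ot1$. So $\Phi\circ\Ad\cU=\Tr_\nabla\ot\thh$, and composing with $j$ gives $\Phi R_1=\Phi$. Since $R_1$ also fixes $k$, it preserves $\vfi\ot\Tr\ot\Tr$. Hence $\vfi R=\vfi$.

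On $\mathfrak B\ot\cQ$, define $j_2(a\ot b\ot b')=Ja^*J\ot R_\cQ(b')\ot R_\cQ(b)$ and $R_2=\Ad(\cU_{12}\cU_{13})\circ j_2$. Then $R_2(\io\ot\de_\cQ)=(\io\ot\de_\cQ)R_1$. Using $j(\cU)=\cU$, we get for $b\in\mathfrak B$ that
$$R_2(b_{12})=\cU_{12}R_1(b)_{13}\cU_{12}^*,\qquad R_2(\cU_{12}b_{13}\cU_{12}^*)=R_1(b)_{12}.$$
Now $m\boxtimes m'=m_{12}\,\cU_{12}(e_{y'y}m')_{13}\cU_{12}^*$ and $R_1(e_{y'y}\ot1)=\cU(e_{yy'}\ot1)\cU^*$. Therefore
$$R_2(m\boxtimes m')=R(m')_{12}\,\cU_{12}\bigl(e_{yy'}R(m)\bigr)_{13}\cU_{12}^*=R(m')\boxtimes R(m),$$
which proves the formula for $\de R$.
\end{proof}

\begin{theorem}\label{thm.main}
The pair $(M,\de)$ is a unimodular measured quantum groupoid with base $X$.
\end{theorem}
\begin{proof}
Propositions \ref{prop.right} and \ref{prop.R} give both invariance formulas on $\tM$. The automorphisms $\gamma_s$ preserve $\Phi_1$ and fix $\al(\tN)$, so they preserve $\vfi$. Averaging over the compact group $S$ shows that $\vfi$ is semifinite on $M$. Theorem \ref{thm.coass} gives the remaining axioms.
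\end{proof}

The next theorem identifies $(M,\de)$ as a deformation of $G_0$. Together with Lemma \ref{lem.form} and Theorem \ref{thm.main} it proves Theorem A. Its proof is given in Section 5.

\begin{theorem}\label{thm.gen}
There are a dense subspace $\cK^\infty\subseteq\cK$, invariant under all $\ell_x$ and $r_y$, and a matrix $Y$ of adjointable operators on $\cK^\infty$ that commute with these projections. The closure of every $Y(f)$ is affiliated with $M$. Writing $Y_\vp$ for the closure of $Y(\xi_\vp^-,\xi_\vp)$, we have the following.
\begin{enumerate}
\item On $\ell_xr_y\cK^\infty$, the matrix $Y$ defines a faithful $^*$-representation of $\cO_q(G_{xy})$.
\item For $f\in\cO_q(G)$, the operator $\de(\overline{Y(f)})$ extends the operator $\sum Y(f_{(1)})\odot Y(f_{(2)})$ on $\de(1)(\cK^\infty\odot\cK^\infty)$.
\item $\vfi=(\Tr_M)_{|Y_{2\rho}|}$ for a normal semifinite faithful trace $\Tr_M$ on $M$.
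\item Let $M_1\subseteq M$ be a von Neumann subalgebra that contains all $\ell_x,r_x$, with which all $Y_\vp$ are affiliated, and such that $\de(M_1)\subseteq M_1\ot M$. Then $M_1$ contains every $\ell_xM\ell_x$. In particular $M_1=M$ if $X$ is a point.
\end{enumerate}
\end{theorem}

Since $\ell_xr_y\neq0$ for all $x,y$, the corner $\ell_xr_xM\ell_xr_x$ is not invariant under $\de$ unless $X$ is a point. This is how the obstruction found by Woronowicz shows up here. When $\Gamma$ is large enough, we can avoid it by passing to the normalizer.

\begin{theorem}\label{thm.norm}
Let $G$ be simply connected, let $\tau=\io$, and suppose that $\Gamma$ is transitive on $X$. Then
$$M^\natural=(N^\Gamma\ot L^\infty_q(U))\cap\al(N^\Gamma)'$$
is a unimodular locally compact quantum group. Theorem \ref{thm.gen} holds for it with the algebra $\bigoplus_y\cO_q(G_{xy})$, which deforms the normalizer $\bigsqcup_yG_{xy}$ of $G_{xx}$ in $G$.
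\end{theorem}
\begin{proof}
Here $S$ is trivial, and $\Gamma$ acts freely on $X\subseteq T$. So $N^\Gamma$ is a type I factor, and we may take it as $N_0$. The action $\al$, the state $\om$ and the torus action restrict to $N^\Gamma$. Sections 3 and 4 used nothing else, so they apply to $N^\Gamma$ with a one-point base.

Multiplication by $\ell_x$ identifies $M^\natural$ with $\ell_xM\ell_x$. The projections $p_\zeta=\sum_y\ell_yr_{\zeta y}$, for $\zeta\in\Gamma$, lie in $M^\natural$, and (\ref{eq.box}) gives $\de(p_\zeta)=\sum_{\zeta'\zeta''=\zeta}p_{\zeta'}\ot p_{\zeta''}$. They single out the components of the normalizer. The statements about $Y$ are proved at the end of Section 5.
\end{proof}

\begin{proof}[Proof of Theorem B]
The number of open orbits is the index in $W^\tau$ of the Weyl group of a maximal compact subgroup of $G_0$. For the first five families in Theorem B, the group $W^\tau$ has type $B_n$, $C_n$, $C_n$, $B_n$, $F_4$. The maximal compact subgroups are $SO(2n+1)$, $O(2n)/\pm1$, $Sp(n)$, $Spin(2n+1)$, $F_4$, and they have the same Weyl groups. So $X$ is a point and Theorem A applies.

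For $Spin(2n,1)$ we have $\tau=\io$, and the index of $W(D_n)$ in $W(B_n)$ is $2$. The circle $(1-\theta)T$ contains the non-trivial central element, which must exchange the two points of $X$. So Theorem \ref{thm.norm} applies.
\end{proof}

For the normalizer of $Spin(2,1)$, the algebra $N^\Gamma$ is that of the quantum projective plane. By \cite{DC2}, the result is then the quantum group of \cite{KK}, and Theorem \ref{thm.gen}(3) becomes their formula for the Haar weight.

\section{Proof of the theorem on the matrix coefficients}

We prove Theorem \ref{thm.gen}, using the Cholesky matrix $C$ of Proposition \ref{prop.chol}. The main difficulty is that $C$ and $C^{-1}$ are both unbounded, so we need a domain that suits $C\ot1$ and $\al(C)$ at once.

Put $\hC=vC$ and $E=\sum_x1_xE_x$. From Proposition \ref{prop.chol} and (\ref{eq.La}) we get
\begin{equation}\label{eq.hC}
\hC^\ot=\Omega\,\hC_1\hC_2,\qquad Z=\tau(\hC)^*E\hC,\qquad g_s\hC g_s^*=\hC s .
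\end{equation}
Let $\cD_1\subseteq\cH_X\ot\cL$ be the intersection of the domains of the $\la_\mu\ot1$, with the graph topology. The entries of $\hC\ot1$ and $1\ot u$, and their adjoints, act continuously on $\cD_1$. So the same holds for the matrix $\Xi=\hC u$.

\begin{lemma}\label{lem.key}
For $f\in F$, the operator $\al(f)$ maps $\cD_1$ continuously into itself, and on $\cD_1$ we have
\begin{equation}\label{eq.key}
\Xi\,\al(\hC^{-1}f\hC)=\al(f)\,\Xi .
\end{equation}
\end{lemma}
\begin{proof}
First let $f\in F_N$, with isotypic components $f_\vp\in\cA$. The first leg of $\al(f_\vp)$ involves only weights of $V_\vp$. By (\ref{eq.La}), the norm of $(\la_\mu\ot1)\al(f_\vp)(\la_\mu^{-1}\ot1)$ is at most $\|f_\vp\|$ times an exponential in $|\vp|$. By Lemma \ref{lem.decay}, the series $\al(f)=\sum_\vp\al(f_\vp)$ therefore converges as a series of continuous operators on $\cD_1$.

For $a\in\cA$, Eq.~(\ref{eq.half}) and $Ca^+=aC$ give $Cu\,\al(a^+)=\al(a)\,Cu$. Apply this to $a=f_\vp$ and sum, using $(f_\vp)^+=(C^{-1}fC)_\vp$. Since $v$ is central in $N$, we obtain (\ref{eq.key}) for $f\in F_N$.

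Next, $\al(g_s)=g_s\ot g_s$ commutes with $\la_\mu\ot1$, and $\al(g_s)\,\Xi\,\al(g_s)^*=\hC s\,s^{-1}us=\Xi s$. By (\ref{eq.hC}), Eq.~(\ref{eq.key}) thus holds for $g_s$, and hence for the spectral projections of $s\mapsto g_s$. Products of these two kinds of elements span $F$.
\end{proof}

Put $\cD=\al(F)\cD_1$. This is a dense subspace of $\cH_X\ot\cL$ contained in $\cD_1$. The entries of $\hC^{\pm1}$ and their adjoints are multipliers of $F$, so $\al(\hC)^{\pm1}$ is adjointable on $\cD$.

The entries of $\Xi$ preserve $\cD$. Indeed, given $f'\in F$ and a module, choose $f\in F$ with $f\hC f'=\hC f'$. Then (\ref{eq.key}) gives $\Xi\,\al(f')=\al(f)\,\Xi\,\al(f')$. The adjoint of (\ref{eq.key}) shows directly that the entries of $\Xi^*$ preserve $\cD$. So we can define a matrix of adjointable operators on $\cD$ by
\begin{equation}\label{eq.Y}
Y=\Xi\,\al(\hC)^{-1}=\hC\,u\,\al(\hC)^{-1}.
\end{equation}

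By (\ref{eq.key}) we have $Y\al(f)\al(\hC)=\al(f)Y\al(\hC)$. So the entries of $Y$ commute with $\al(F)$, and hence with the $r_y$ and with the entries of $\al(\hC)$. They also commute with the $\ell_x$ and with $1\ot\cQ'$, which preserve $\cD$. Finally, $\gamma_s$ is implemented by a unitary that preserves $\cD$ and commutes with $\Xi$ and $\al(\hC)$. It follows that the closure of each $Y(f)$ is affiliated with $M$.

Let $\cH^0$ be the span of our basis of $\cH$. Since $F$ contains the matrix units, we have $\cD=\cK^\infty\odot\cH^0$ for a dense subspace $\cK^\infty\subseteq\cK$. The matrix $Y$ acts on the first factor only, and we keep the name $Y$ for this action.

\begin{proof}[Proof of Theorem \ref{thm.gen}(3)]
Put $A_\vp=\la_{w_0\vp}\ot|b_\vp|$. By Eqs.~(\ref{eq.b}) and (\ref{eq.La}), the unitaries $A_\vp^{it}$ and $\al(\la_\vp^{it})$ induce the same automorphism of $\al(\tN)$. So they commute with each other, and the positive operator $A_\vp\al(\la_\vp)^{-1}$ commutes with $\al(\tN)$. Its imaginary powers preserve $\cD$, which is therefore a core for it. As $\hC$ is triangular, (\ref{eq.Y}) yields
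\begin{equation}\label{eq.polar}
\ph Y_\vp=(v_{w_0\vp}\ot\ph b_\vp)\,\al(v_\vp)^*,\qquad|Y_\vp|=A_\vp\,\al(\la_\vp)^{-1}.
\end{equation}
The modular group of $\Phi_1$ is $\Ad A_{2\rho}^{it}$. By (\ref{eq.phi}), the modular group of $\vfi$ is then $\Ad|Y_{2\rho}|^{it}$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gen}(1)]
By (\ref{eq.hC}) we have $\Xi^\ot=\Omega\,\Xi_1\Xi_2$ and
$$\tau(\Xi)^*(E\ot1)\,\Xi=\al(Z)=\tau(\al(\hC))^*\,\al(E)\,\al(\hC).$$
Substitute $\Xi=Y\al(\hC)$, and use that the entries of $Y$ and $\al(\hC)$ commute. This gives $Y^\ot=\Omega Y_1Y_2\Omega^{-1}$ and $\tau(Y)^*(E\ot1)Y=\al(E)$. On $\ell_xr_y\cD$ these are the relations (\ref{eq.rel}).

To prove faithfulness, we first show that the kernel is graded. Let $t\in T^\tau$ and $\chi\in(1-\tau)P$. The automorphism $\sR_t$ of $\tN$ is implemented by an imaginary power of some $\la_\mu$, and it sends $\hC$ to $t^{-1}\hC t$. The automorphism $\Ad v_\chi$ belongs to the dual action of $\hat S$, and it sends $\hC$ to $q^\chi\hC$. Let $\hat\chi$ be the corresponding dual automorphism of $\cQ$. Then the four automorphisms
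$$\sR_t\ot\sL_t,\qquad \io\ot\sR_t,\qquad \Ad v_\chi\ot\hat\chi^{-1},\qquad \io\ot\hat\chi$$
are implemented by unitaries that preserve $\ell_xr_y\cD$. They send $Y$ to $t^{-1}Y$, $Yt$, $q^\chi Y$ and $Yq^{-\chi}$, respectively. The matrices $t$ and $q^\chi$ together separate the weights. So the kernel is graded by left and right weights.

The kernel is therefore also an ideal for the untwisted product of $\cO_q(G)$. The localization of $\cO_q(G)$ at the normal elements $u(\xi_\vp^-,\xi_\vp)$ and $u(\xi_\vp,\xi_\vp^-)$ has no non-trivial bigraded ideals, see \cite[Chs.~9--10]{Jo} and \cite[Sec.~4]{HLT}. So a non-zero kernel would contain a product of such elements. But $Y_\vp$ and $Y_\vp^*$ are injective by (\ref{eq.polar}). By (\ref{eq.rel}), each $Y(\xi_\vp,\xi_\vp^-)$ is a non-zero multiple of a restriction of some $Y_{\vp'}^*$. As $\ell_xr_y\neq0$, the kernel is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gen}(2)]
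Repeat the construction on $\cH_X\ot\cL\ot\cL$, with $\al_2$ in place of $\al$. The matrix $u$ is replaced by $u'u''$, where $u'$ and $u''$ are the copies of $u$ on the two factors $\cL$. Call the results $\cD_1'$, $\cD'$ and $Y'$. The representation $\de_\cQ$ is unitarily equivalent to an amplification, and the operators $Y'(f)\al_2(f')$, with $f'\in F$, are continuous on $\cD_1'$. Hence $\overline{Y'(f)}=(\io\ot\de_\cQ)(\overline{Y(f)})$.

The decomposition $\cH_X\ot\cL=\cK\ot\cH$ identifies $\cH_X\ot\cL\ot\cL$ with $\Pi(\cK\ot\cH_X\ot\cL)$, and this implements Lemma \ref{lem.box}. We claim that $\Pi(\cK^\infty\odot\cD_1)\subseteq\cD_1'$, and that on this space
\begin{equation}\label{eq.claim}
\hC u'=Y\cdot\hC .
\end{equation}
On the right is the matrix product of $Y$, acting on $\cK^\infty$, with $\hC$, acting on $\cD_1$.

Take $\xi\in r_y\cK^\infty$ and $\eta\in\ell_y\cD_1$. If $\eta$ involves finitely many basis vectors of $\cH$, then (\ref{eq.claim}) and its adjoint hold on $\xi\ot\eta$ by the definition of $Y$. In general, approximate $\eta$ in $\cD_1$ by such vectors $\eta_n$. Then the adjoint of each entry of $\hC u'$, applied to $\xi\ot\eta_n$, converges. The last row of $\hC u'$ on $V_\vp$ is $v_{w_0\vp}\la_{w_0\vp}\ot u(\xi_\vp^-,\,\cdot\,)$. As $u$ is unitary, it follows that $\la_{w_0\vp}$, acting on the original first leg and applied to $\xi\ot\eta_n$, converges. Every $\la_\mu$ with $\mu\in P$ is the product of some $\la_{w_0\vp}$ and a power of the bounded operator $\la_{2\rho}$. So $\xi\ot\eta_n$ converges in $\cD_1'$, and the claim follows.

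In particular $\Pi(\cK^\infty\odot\cD)\subseteq\cD'$, and on this space
$$Y'\al_2(\hC)=\hC u'u''=Y\cdot\Xi=(Y\cdot Y)\,\al_2(\hC).$$
Cancelling $\al_2(\hC)$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gen}(4)]
Let $\cE\cong M_1\ot N_0$ be the von Neumann algebra generated by $M_1$ and $\al(\tN)$. By (\ref{eq.box}) we have $(\io\ot\de_\cQ)(\cE)\subseteq\cE\ot\cQ$. By (\ref{eq.polar}), $\cE$ contains $v_{w_0\vp}\ot\ph b_\vp$ and $A_\vp^{it}$.

The unitary $\ph b_\vp$ has the same left and right weights as $b_\vp$, and $h(b_\vp^*\ph b_\vp)>0$. So its component of type $V_\vp$ is a non-zero multiple of $b_\vp$. Slicing the comultiplication, we find that $\cE$ contains $v_{w_0\vp}\ot u(\xi_\vp^-,\eta)$ for every $\eta$. These last rows generate $\cO_q(U)$ as a $^*$-algebra. Hence $\cE$ contains $v_{\wt\xi}\ot u(\xi,\eta)$ for all weight vectors $\xi,\eta$.

It follows in turn that $\cE$ contains $1\ot|b_\vp|$, all $\la_\mu^{it}\ot1$, and the unitaries $g_s\ot1$ and $1\ot g_s$. For a weight vector $a\in\cA$, the identity $a\ot1=\sum\al(a_{(1)})(1\ot\kappa(a_{(2)}))$ shows that $av_{\wt a}^*\ot1\in\cE$.

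All these elements are $\gamma$-invariant. Together with the $\ell_x$ they generate an algebra $\cE_0\subseteq\cE$. The unitaries $v_\mu\ot1$ normalize $\cE_0$, and together with $\cE_0$ they generate $\tN\ot\cQ$. They satisfy $\gamma_s(v_\mu\ot1)=\mu(s)\,v_\mu\ot1$, and $v_\mu=1$ if $\mu$ is trivial on $S$. Averaging over $S$ gives $\cE_0=(\tN\ot\cQ)^\gamma$. Therefore $\ell_xM\ell_x\subseteq\cE\cap\al(N_0)'=M_1$.
\end{proof}

It remains to complete the proof of Theorem \ref{thm.norm}. The matrix $C$ is $\Gamma$-invariant. So the restrictions of $\cD$ and $Y$ to the range of $\ell_x$ are the objects built in the same way from $N^\Gamma$ and $\cA^\Gamma$. Parts (1) and (3) follow by restriction. The proofs of (2) and (4) do not use the matrix $E$, and they apply to $N^\Gamma$ with a one-point base.

\section{Appendix}

We collect the two facts about $N$ used above. They do not depend on Lemma \ref{lem.cross}(3) or on anything after it, apart from the definitions of $F$ and $F_N$. Decompositions like the first one go back to Joseph and Letzter, see \cite{Jo}; for the quantum Cholesky map compare \cite{DF,DMo,DC4}. The use of finitely supported elements and quantum traces in the second one follows Vaksman \cite{Vk}.

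For $a\in\cA$, define matrices over $\cA$ by
$$a^+=\sum a_{(1)}\,(\io\ot a_{(2)})(\cR^{-1}),\qquad a^-=\sum a_{(1)}\,(a_{(2)}\ot\io)(\cR).$$
Both depend multiplicatively on $a$, and $(a^+)^*=(a^*)^-$. The matrix $a^+$ is upper triangular with diagonal $q^{\wt a}a$, and $a^-$ is lower triangular with diagonal $q^{-\wt a}a$. The relation $\cR u_1u_2=u_2u_1\cR$ gives
\begin{equation}\label{eq.half}
u\,\al(a^+)=\al(a)^+\,u ,
\end{equation}
where on the right $+$ acts on the first leg.

The matrix $Z$ commutes with the braiding. So (\ref{eq.K}) implies the reflection equation $Z_1(\cR_\tau Z_2\cR^{-1})=(\cR_{21}^{-1}Z_2\cR_{\tau,21})Z_1$. This says that
\begin{equation}\label{eq.RE}
Za^+=\tau(a^-)Z
\end{equation}
when $a$ is an entry of $Z$. By multiplicativity it holds for all $a\in\cA$. From (\ref{eq.K}) and the triangularity of $\cR$ we also get
\begin{equation}\label{eq.top}
Z(\xi_\vp\ot\xi_\chi,\eta\ot\eta')=q^{(\vp,\chi)-(\wt\eta,\tau\chi)}\,Z(\xi_\vp,\eta)\,Z(\xi_\chi,\eta').
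\end{equation}
The corner entries of (\ref{eq.RE}), (\ref{eq.top}) and the second relation in (\ref{eq.K}) give (\ref{eq.Z}).

Let $\cB$ be the $^*$-algebra of multipliers of $F$ generated by $\cA$, the $\epsilon_\mu$ and the $\la_\mu$. Each of its elements is a finite sum of terms $b\la_\mu$, with $b\in N$ a weight vector. Let $\cA_0\subseteq\cB$ be generated by $\cA$ and the $Z_\vp^{-1}$.

\begin{proposition}\label{prop.chol}
There is an upper triangular matrix $C$ over $\cB$ with diagonal $\la$, such that $\la^{-1}C$ has entries in $\cA_0$, the entry $C(\xi,\eta)$ has weight $\wt\eta-\wt\xi$, and
$$C^\ot=C_1C_2,\qquad Ca^+=aC\ \ (a\in\cA),\qquad Z=\tau(C)^*DC .$$
Here $D$ is the diagonal matrix with entries $D_\mu=q^{-(\mu,\mu-\tau\mu)/2}\epsilon_\mu$.
\end{proposition}
\begin{proof}
Define the top rows by $C(\xi_\vp,\eta)=\la_\vp Z_\vp^{-1}Z(\xi_\vp,\eta)$. By (\ref{eq.Z}), (\ref{eq.La}) and (\ref{eq.top}),
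$$C(\xi_\vp\ot\xi_\chi,\eta\ot\eta')=C(\xi_\vp,\eta)\,C(\xi_\chi,\eta').$$
So $C$ is a homomorphism on the subalgebra of $\cO_q(G)$ spanned by the top rows, and it sends the corners to the invertible elements $\la_\vp$. The localization of this subalgebra at the corners is the quantized function algebra $\cO_q(B)$ of the Borel subgroup \cite[Ch.~9]{Jo}. Thus $C$ extends to a homomorphism $\cO_q(B)\to\cB$. This is an upper triangular matrix with $C^\ot=C_1C_2$. The claims on the diagonal, on $\la^{-1}C$ and on the weights can be checked on generators, where they are clear.

The formula $a\triangleleft f=a^+(f)$ defines a right action of $\cO_q(B)$ on $\cA$. The relation $Ca^+=aC$ reads $\sum C(f_{(1)})(a\triangleleft f_{(2)})=aC(f)$. The elements $f$ that satisfy it for all $a$ form a subalgebra. This subalgebra contains the top rows by (\ref{eq.RE}), and the inverses of the corners by (\ref{eq.La}). So the relation holds for all $f$. Taking adjoints gives $C^*a=a^-C^*$.

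Now put $D'=(\tau(C)^*)^{-1}ZC^{-1}$. By (\ref{eq.RE}) and the relations just proved, the entries of $D'$ commute with $\cA_0$. The first relation in (\ref{eq.K}) can be written as $Z^\ot=\tau(C_2)^*Z_1(\tau(C_2)^*)^{-1}Z_2$. Hence
$$D'^{\ot}=D'_1C_1D'_2C_1^{-1}=D'_1\la_1D'_2\la_1^{-1}.$$
By the definition of $C$, the top row of $D'$ on $V_\vp$ has the single non-zero entry $\la_{\tau\vp}^{-1}Z_\vp\la_\vp^{-1}=D_\vp$. The same holds for its first column, because $D'^*=c^{-1}\tau(D')$.

Let $\eta\in V$ have weight $\mu$. For $\vp$ sufficiently dominant, $V\ot V_\vp$ contains a highest weight vector $\zeta$ of weight $\mu+\vp$ whose component along $V\ot\xi_\vp$ is $\eta\ot\xi_\vp$. Computing $D'^\ot(\zeta,\eta'\ot\xi_\vp)$ in two ways gives
$$D'(\eta,\eta')\,\la_{\wt\eta'}D_\vp\la_{\wt\eta'}^{-1}=\langle\eta,\eta'\rangle\,D_{\mu+\vp}.$$
By (\ref{eq.La}), this says that $D'(\eta,\eta')=\langle\eta,\eta'\rangle D_\mu$. So $D'=D$.
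\end{proof}

For $f\in N$, let $f_\vp\in\cA$ be its component in the span of the entries of $u^{V_\vp}$.

\begin{lemma}\label{lem.decay}
Let $f\in F_N$. Then
$$(C^{-1}fC)_\vp=(f_\vp)^+,\qquad(C^*f(C^*)^{-1})_\vp=(f_\vp)^-,$$
and $\|f_\vp\|=O(e^{-k|\vp|})$ for every $k>0$.
\end{lemma}
\begin{proof}
The entries of $f^+:=C^{-1}fC$ lie in $F_N$. Work in a basis of weight vectors of some module. We have $(C^{-1})_{ik}=C(\kappa(u_{ik}))$. By (\ref{eq.La}) and the formula for $\kappa^2$, it follows that $d\,(C^{-1})_{ik}\,d^{-1}=C(\kappa^{-1}(u_{ik}))$. Since $\sum_ku_{kj}\kappa^{-1}(u_{ik})=\delta_{ij}$, the trace property gives $\tom(C^{-1}f'C)=\tom(f')1$ for $f'\in F$.

Apply this to $f'=fe_0$, where $e_0=\int_Sg_s\,ds$. The projection $e_0$ commutes with $\la$, and $\tom(f_1e_0f_2)=\om(f_1f_2)$ for $f_1,f_2\in F_N$. So we obtain $\om(f^+)=\om(f)1$. Replacing $f$ by $af$ gives
$$\om(a^+f^+)=\om(af)1\qquad(a\in\cA).$$
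By the invariance of $\om$, the same identity holds with $f_\vp$ in place of $f$. Let $a$ run through the isotypic component conjugate to that of $V_\vp$. Then $b=(f^+)_\vp-(f_\vp)^+$ satisfies $\om(a^+b)=0$ for all such $a$. The matrix $a^+$ is triangular, and its diagonal entries are invertible linear functions of $a$. Starting from the last row, we conclude that $b=0$. This is the first formula, and the second one is its adjoint.

The entries of $a^\pm$ are obtained by letting the entries of the $L$-operators in $U_q(\fg)$ act on $a$. The quantum Casimir element of the adjoint representation is a polynomial in these entries. It acts on $V_\vp$ as the scalar $c_\vp=\sum_\mu q^{2(\vp+\rho,\mu)}$, where $\mu$ runs through the weights of the adjoint representation. Applying the two formulas repeatedly, we find for each $n$ an element of $F_N$ with components $c_\vp^nf_\vp$. So $c_\vp^n\|f_\vp\|_2$ is bounded in $\vp$. Since $c_\vp$ grows exponentially in $|\vp|$, the norms $\|f_\vp\|_2$ decay faster than any exponential. By the Schur orthogonality relations, $\|f_\vp\|$ exceeds $\|f_\vp\|_2$ by at most an exponential factor.
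\end{proof}

\end{document}
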